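\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\ii{\mathrm i}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\av#1{\left\langle #1\right\rangle}

\begin{document}

\title[Oscillation of polynomial linear systems]
{Oscillation of linear systems with polynomial coefficients:
the order of growth of the number of zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an $n$-dimensional linear system whose matrix is a polynomial of degree less than $m$ and of size $M$, we replace the Grigoriev--Yakovenko bound $M^{2^{O(n^2m)}}$ for the number of zeros in the unit disk by $O(n^3m+M)$. This is the exact order when $m\ge n\log n$, although a single zero has multiplicity only $O(n^2m)$. For all other $n,m$ we find the order up to a factor $\log^4n$.
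\end{abstract}

\maketitle

\section{Background on counting zeros of linear systems}

\subsection{Novikov's example}
For a monic scalar linear differential equation, the order and the size of the coefficients control the number of zeros of every solution; see the survey \cite{NY}. Novikov \cite{Nov} showed that this fails for systems, already in dimension two, unless the degree of the coefficients is restricted as well. We therefore consider
\begin{equation}\label{sys}
 x'=A(t)x,\qquad A(t)=\sum_{k=0}^{m-1}A_kt^k,\qquad x\in\C^n,
\end{equation}
and count, with multiplicities, the zeros in $\mathbb D=\{|t|<1\}$ of a function $y=\xi x\not\equiv0$, where $\xi$ is a constant row. Vectors carry the Euclidean norm and matrices the operator norm.

For $m=1$ the function $y$ is an exponential polynomial, and it has $O(n+|A_0|)$ zeros in $\mathbb D$ by Tijdeman's theorem \cite{Tij}; see also \cite{Voo}. From now on $n,m\ge2$.

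\subsection{The Grigoriev--Yakovenko theorem and later work}
Improving a result of Grigoriev \cite{Gri}, Yakovenko \cite[Theorem 1]{Yak} proved that if all $|A_k|\le M$, then $y$ has at most
\begin{equation}\label{old}
 \max(M,2)^{2^{O(n^2m)}}
\end{equation}
zeros in $\mathbb D$. The proof bounds the coefficients of the scalar equation for $y$ by effective real algebraic geometry. This approach was carried over to Fuchsian systems and Abelian integrals in \cite{BY,BNY}, again with two exponentials. We know of no better published bound for the class \eqref{sys}.

Polynomial bounds have recently appeared in two neighbouring problems. Binyamini, Kiro, Logunov, Novikov and Zakharov \cite{BKLNZ} bound by $4n^3m+n$ the number of real zeros of a linear combination of $n$ powers of positive polynomials of degree $m$. Dong, Liu and Sun \cite{DLS} obtain a polynomial bound for Abelian integrals. Both papers apply a Rolle-type argument to a chain of Wronskians, and \cite{DLS} treats all Wronskians of a given order as one exterior vector, as we do below. That method can be expected to give some polynomial bound for \eqref{sys} too. Our subject is the true order of growth.

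\subsection{The results}
Write $\av f_r$ for the mean of $f$ over the circle $|t|=r$. Let $Z(n,m,M)$ be the supremum of the number of zeros of $y$ in $\mathbb D$ over all $x$, $\xi$ and all systems \eqref{sys} with
\[
 \av{|A|}_1\le M.
\]
The letters $C,c$ denote positive absolute constants, which may change from line to line, and $\asymp$ means equality up to such constants.

\begin{Thm}\label{upper}
For all $n,m\ge2$ and $M\ge0$,
\[
 Z(n,m,M)\le C\bigl(n^2m\,\min\{n,\ m\log^3n\}+M\bigr).
\]
\end{Thm}

\begin{Thm}\label{lower}
For all $n,m\ge2$ and $M\ge1$,
\[
 Z(n,m,M)\ge c\bigl(n^2m\,\min\{n,\ 1+m/\log n\}+M\bigr).
\]
\end{Thm}

\begin{Cor}
Let $M\ge1$. If $m\ge n\log n$, then $Z(n,m,M)\asymp n^3m+M$. If $M\ge n^2m^2\log^3n$, then $Z(n,m,M)\asymp M$. In all cases the two bounds differ by a factor at most $C\log^4n$.
\end{Cor}

\begin{Rem}
Under the hypothesis $|A_k|\le M$ of \eqref{old}, both theorems hold with the summand $M$ replaced by $M\sqrt{m\min\{m,n\}}$; see \S\ref{sec:coef}. So for $m\ge n\log n$ and $M\ge 1$ the exact order of the quantity estimated in \eqref{old} is $n^3m+M\sqrt{nm}$.
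\end{Rem}

\begin{Rem}
The system depends on $n^2m$ parameters, and the classical Wronskian argument bounds the multiplicity of one zero by $O(n^2m)$. This and Tijdeman's theorem suggest the bound $O(n^2m+M)$. Theorem~\ref{lower} disproves it.
\end{Rem}

We prove the cubic bound in \S\ref{sec:cubic}, its refinement for small $m$ in \S\ref{sec:low}, and Theorem~\ref{lower} in \S\ref{sec:ex}. Throughout,
\[
 d=n^2m.
\]

\section{From the system to a chain of inequalities}\label{sec:cubic}

\subsection{The osculating frame}
Assume $|\xi|=1$. For a row function $\eta$ put $\nabla\eta=\eta'+\eta A$, so that $(\eta x)'=(\nabla\eta)x$. Extend $\nabla$ to exterior products by the Leibniz rule. Let
\[
 \xi_k=\nabla^k\xi,\qquad \omega_0=1,\qquad \omega_k=\xi_0\wedge\dots\wedge\xi_{k-1}\quad(1\le k\le n).
\]
The rows $\xi_k$ are those of \cite{Yak}, and the $\omega_k$ are the associated curves of the Weyl--Ahlfors theory \cite{Ahl}. Each $\omega_k$ is a polynomial vector of degree at most $d$.

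In proving upper bounds we may assume $\omega_n\not\equiv0$. Indeed, this holds for a constant matrix having $\xi$ as a cyclic vector, hence for generic $A$. By Hurwitz's theorem, a small perturbation does not decrease the number of zeros in $\mathbb D$.

Away from the zeros of $\omega_n$, orthogonalization of $\xi_0,\dots,\xi_{n-1}$ gives the rows $e_1,\dots,e_n$ of a unitary matrix $U(t)$, with
\[
 \xi_{k-1}\in g_ke_k+\operatorname{span}(e_1,\dots,e_{k-1}),\qquad g_k=|\omega_k|/|\omega_{k-1}|.
\]
Put $h_k=g_{k+1}/g_k$ and $z=Ux$. For $k<n$ we have
\begin{equation}\label{nabla}
 \nabla\omega_k=\omega_{k-1}\wedge\xi_k
 =\alpha_k\omega_k+h_k|\omega_k|\,e_1\wedge\dots\wedge e_{k-1}\wedge e_{k+1}
\end{equation}
with a scalar $\alpha_k$. The two terms are orthogonal, so
\begin{equation}\label{hk}
 |\alpha_k|,\ h_k\le|\omega_k'|/|\omega_k|+n|A|.
\end{equation}

Let $t$ move along a segment with unit velocity $\zeta$, and let the dot denote differentiation along it. Then $\dot z=Bz$, where $B=(\dot U+\zeta UA)U^*$. The matrix $\dot UU^*$ is skew-Hermitian. Since $\dot\xi_j+\zeta\xi_jA=\zeta\xi_{j+1}$, the row $\dot e_k+\zeta e_kA$ equals $\zeta\xi_k/g_k$ modulo $e_1,\dots,e_k$. Therefore
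\begin{equation}\label{B}
 |B+B^*|\le2|A|,\qquad B_{k,k+1}=\zeta h_k,\qquad B_{kj}=0\quad(j>k+1).
\end{equation}
Define
\[
 \varphi_k=g_k\,|(z_1,\dots,z_k)|,\qquad \varphi_{n+1}=0,\qquad
 \Psi_\rho=\sum_{k=1}^n\rho^{k-1}\varphi_k .
\]
Note that $\varphi_1=|y|$. A substitution $t\mapsto s+\rho t$ replaces $A$ by $\rho A$ and turns $\Psi_\rho$ into $\Psi_1$.

\begin{Lem}\label{chain}
Almost everywhere on a segment avoiding the zeros of $\omega_n$,
\[
 |\dot\varphi_k|\le\bigl(|A|+|\dot g_k/g_k|\bigr)\varphi_k+\varphi_{k+1},\qquad
 |\dot\Psi_\rho|\le\bigl(|A|+\max_k|\dot g_k/g_k|+1/\rho\bigr)\Psi_\rho .
\]
\end{Lem}

\begin{proof}
By \eqref{B}, the derivative of $\frac12|(z_1,\dots,z_k)|^2$ is at most $|A|\,|(z_1,\dots,z_k)|^2+h_k|z_kz_{k+1}|$ in absolute value, the last term being absent for $k=n$. Since $g_kh_k=g_{k+1}$, this gives the first inequality. The second follows by summation.
\end{proof}

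The system has thus been replaced by triangular inequalities in which $|A|$ occurs with coefficient one.

\subsection{Polynomial vectors}

\begin{Lem}\label{poly}
Let $\omega\not\equiv0$ be a polynomial vector of degree at most $d$.
\begin{enumerate}
\item $\av{\,\bigl|\partial_r\log|\omega|\bigr|\,}_r\le d/r$.
\item The total variation of $\log|\omega|$ on the segment $[s+v,t+v]$, averaged over the disk $|v|\le\delta$, is at most $Cd\log(1+|t-s|/\delta)$.
\item For every closed disk $K$ of radius $R$ there are at most $d$ points $a$ such that, for $t\in K$,
\[
 \log\frac{\max_K|\omega|}{|\omega(t)|}\le\sum_a\log\Bigl(1+\frac{2R}{|t-a|}\Bigr).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Up to an additive constant, $\log|\omega|$ is the average of $\log|\lambda(\omega)|$ over the unit linear functionals $\lambda$. So it suffices to prove (1) and (2) for $\omega=t-a$, $d=1$. For (1), use
\[
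 r\,\partial_r\log|t-a|=\frac12+\frac12\cdot\frac{r^2-|a|^2}{|t-a|^2},
\]
where the last fraction is a Poisson kernel up to sign. For (2), the average of $|\sigma+v-a|^{-1}$ over $|v|\le\delta$ is at most $C/(\delta+|\sigma-a|)$; integrate this over $\sigma\in[s,t]$. For (3), choose a unit functional $\lambda$ with $\max_K|\lambda(\omega)|=\max_K|\omega|$ and factor $\lambda(\omega)$.
\end{proof}

For $|s|=1$ put $\mu(s)=\frac4m\max_{|t-s|\le4/m}|A(t)|$. Subharmonicity of $|t^{m-1}A(1/t)|$ gives the first of the inequalities
\begin{equation}\label{mu}
 \av{|A|}_r\le r^{m-1}M\quad(r\ge1),\qquad \av\mu_1\le CM/m .
\end{equation}
The second follows because the maximum in $\mu(s)$ is at most four times the mean of $|A|$ over the disk $|t-s|\le8/m$.

\subsection{A reverse inequality}
Clearly $|y|\le\Psi_\rho$. We need a converse on average. It is a form of the lemma on the logarithmic derivative, with an error term that must not contain $\log m$.

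\begin{Lem}\label{local}
Suppose that $\omega_n(s)\ne0$ and that on the disk $|t-s|\le\rho$ we have $\rho|A|\le1$ and $|\omega_k(t)-\omega_k(s)|\le\frac12|\omega_k(s)|$ for all $k$. Then $\log\Psi_\rho(s)$ exceeds the mean of $\log|y|$ over the circle $|t-s|=\rho/2$ by at most $Cn\log n$.
\end{Lem}

\begin{proof}
Rescale so that $s=0$ and $\rho=1$. For $|t|\le\frac12$ Cauchy's inequality gives $|\omega_k'|\le2|\omega_k|$. Hence $|y|\le C\Psi_1(0)$ there, by Lemma~\ref{chain}.

The contraction $f_k=\iota_x\omega_k$ is holomorphic, and $|f_k|=|\omega_{k-1}|\varphi_k$. Since $\iota_x$ commutes with $\nabla$, formula \eqref{nabla} shows that
\[
 |\nabla f_k-\alpha_kf_k|\ge|\omega_{k-1}|\,g_{k+1}|z_{k+1}|.
\]
Using \eqref{hk} and Cauchy's inequality, we get for $|t|\le\frac14$
\[
 \varphi_{k+1}\le h_k\varphi_k+g_{k+1}|z_{k+1}|
 \le Cn\varphi_k+\frac{|f_k'|}{|\omega_{k-1}|}
 \le Cn\max_{|t'-t|\le1/(4n)}\varphi_k(t').
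\]
Thus $\Psi_1(0)\le(Cn)^n\max_{|t|\le1/4}|y|$.

The function $\log(C\Psi_1(0)/|y|)$ is therefore superharmonic and nonnegative on $|t|\le\frac12$, and it is at most $Cn\log n$ at some point with $|t|\le\frac14$. The Poisson kernel at that point is at least $\frac13$, and the claim follows.
\end{proof}

\begin{Lem}\label{reverse}
Put $\Psi=\Psi_{1/m}$. Then
\[
 \av{\log\Psi}_1\le\av{\log|y|}_{1+1/m}+C(n^2+M/m).
\]
\end{Lem}

\begin{proof}
For a polynomial $p\not\equiv0$ of degree at most $d$ with roots $a$, let
\[
 K_p(s)=|p'(s)/p(s)|+\Bigl(\sum_a|s-a|^{-2}\Bigr)^{1/2}.
\]
If $|t-s|\le1/(4K_p(s))$, then $|\log(p(t)/p(s))|\le\frac14+\frac1{16}$, and so $|p(t)-p(s)|\le\frac12|p(s)|$.

We claim that $\langle K_p^{1/2}\rangle_1\le C\sqrt d$. On $|s|=1$, the fraction $s/(s-a)$ equals $1-(1-s/a)^{-1}$ if $|a|\ge1$, and it is conjugate to $(1-\bar as)^{-1}$ if $|a|<1$. Hence $|p'/p|\le d+|f_1|+|f_2|$, where the $f_j$ are holomorphic in $\mathbb D$, $\Re f_j\ge0$ and $0\le f_j(0)\le d$. Since $|f_j|^{1/2}\le\sqrt2\Re f_j^{1/2}$, we have $\langle|f_j|^{1/2}\rangle_1\le\sqrt{2d}$.

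For the other term of $K_p$, take $\lambda\ge1$ and delete the points of the circle within $1/(\lambda d)$ of a root. They have measure at most $C/\lambda$, and the integral of $\sum|s-a|^{-2}$ over the rest is at most $C\lambda d^2$. So this term exceeds $\lambda d$ only on a set of measure $C/\lambda$. The claim follows.

Now define $\rho(s)$ by
\[
 1/\rho=4\Bigl(m+m\mu+\sum_pK_p\Bigr),
\]
where $p$ runs over the nonzero coordinates of $\omega_1,\dots,\omega_n$. There are fewer than $2^n$ of them. By concavity of the logarithm and \eqref{mu},
\[
 \av{\log\frac1{m\rho}}_1\le2\log\av{(m\rho)^{-1/2}}_1\le Cn+\log(1+M/m).
\]
Lemma~\ref{local} applies at almost every $s$ with $\rho=\rho(s)$, and $\Psi\le(m\rho)^{-n}\Psi_\rho$. The mean of $\log|y|$ over $|t-s|=\rho/2$ is at most its mean over $|t-s|=1/m$. The average of the latter over $|s|=1$ is at most $\av{\log|y|}_{1+1/m}$. It remains to use $n\log(1+M/m)\le n\log n+M/m$.
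\end{proof}

\subsection{The cubic bound}
Let $N$ be the number of zeros of $y$ in $\mathbb D$, and put $R=1+2/m$. Jensen's formula between the radii $1+1/m$ and $R$, together with Lemma~\ref{reverse}, gives
\begin{equation}\label{count}
 N\le(m+2)\av{\log\frac{|y(Rs)|}{\Psi(s)}}_{1}+C(d+M).
\end{equation}
Bound $|y(Rs)|$ by $\Psi(Rs)$ and apply Lemma~\ref{chain} along the radii. By \eqref{mu} and Lemma~\ref{poly}(1), the mean in \eqref{count} is at most
\[
 \int_1^R\Bigl(\av{|A|}_r+m+2\sum_k\av{\,\bigl|\partial_r\log|\omega_k|\bigr|\,}_r\Bigr)dr
 \le\frac2m\,(e^2M+m+2nd).
\]
Hence
\begin{equation}\label{cubic}
 Z(n,m,M)\le C(n^3m+M).
\end{equation}

\section{Systems of low degree}\label{sec:low}

The factor $n$ in the term $nd$ above came from adding the contributions of all the $\omega_k$. On a disk where $A$ is under control, it can be reduced to a power of $\log n$. Put $w_k=|\omega_k|/\max_{|t|\le1}|\omega_k|$.

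\begin{Prop}\label{growth}
Let $m\le n$, $\omega_n\not\equiv0$, and $|A|\le\mu\le n^{12}$ in $\mathbb D$. If $|t|,|s|\le\frac12$ and $\omega_n(s)\ne0$, then
\[
 \log\frac{|y(t)|}{\Psi_1(s)}\le Cd\log n+(\mu+Cd\log^3n)\,|t-s|+\max_k\log\frac1{w_k(s)}.
\]
\end{Prop}

The hypotheses of the proposition are in force until its proof is complete. In particular $d\le n^3$. Put $\nu_0=\lceil\log_2n\rceil$ and $\delta=1/(8\nu_0)$.

\subsection{Corners of the transition matrix}
Let $X(t,s)$ be the transition matrix of \eqref{sys}, and let $T(t,s)=U(t)X(t,s)U(s)^*$. For $i\le j$ denote by $T_{ij}$ the block of $T$ formed by the rows $1,\dots,i$ and the columns $j,\dots,n$. Set
\[
 F_{ij}(t,s)=w_{i-1}(t)\,g_i(t)\,|T_{ij}(t,s)|\,w_j(s)/g_j(s).
\]
This is a constant multiple of $|\omega_i(t)|\,|T_{ij}|\,|\omega_{j-1}(s)|$.

The map $v\mapsto\iota_v\omega_i(t)$ is $|\omega_i(t)|$ times a partial isometry with kernel $\{z_1=\dots=z_i=0\}$. Identify the $(n-1)$st exterior power of the space of rows with $\C^n$. Then the map $\beta\mapsto\omega_{j-1}(s)\wedge\beta$ on the $(n-j)$th exterior power is $|\omega_{j-1}(s)|$ times a partial isometry onto $\{z_1=\dots=z_{j-1}=0\}$. Consequently
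\begin{equation}\label{hol}
 F_{ij}(t,s)=|L_i(t)X(t,s)S_j(s)|
\end{equation}
for polynomial matrices $L_i,S_j$ of degree at most $d$. In particular $\log F_{ij}$ extends to a plurisubharmonic function on $\C^2$.

\begin{Lem}\label{apriori}
For $|t|,|s|\le1-\delta$,
\[
 \log F_{ij}(t,s)\le(\mu+1)|t-s|+C(j-i+1)\,d\log(1+|t-s|/\delta).
\]
\end{Lem}

\begin{proof}
Take a solution for which $z(s)$ is a unit vector with $z_1=\dots=z_{j-1}=0$. The function $\Sigma=\varphi_i+\dots+\varphi_{j-1}+g_j|x|$ equals $g_j(s)$ at $s$ and majorizes $\varphi_i$. By Lemma~\ref{chain},
\[
 |\dot\Sigma|\le\Bigl(\mu+1+\sum_{k=i}^j|\dot g_k/g_k|\Bigr)\Sigma.
\]
So $\log F_{ij}(t,s)$ is at most $(\mu+1)|t-s|$ plus twice the sum of the variations of $\log|\omega_k|$, $i-1\le k\le j$, on $[s,t]$, provided that this segment avoids the zeros of $\omega_n$. Apply this at $(t+v,s+v)$, average over $|v|\le\delta$, and use subharmonicity in $v$ and Lemma~\ref{poly}(2).
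\end{proof}

We say that $F$ is \emph{of type} $(r,a,G)$ if
\[
 \log F(t,s)\le a+G|t-s|\qquad\text{for }|t|,|s|\le r.
\]

\begin{Lem}\label{compose}
Let $i<k<j-1$ and $r\le1$. If $F_{ik}$, $F_{i,k+1}$, $F_{kj}$ and $F_{k+1,j}$ are of type $(r,a,G)$, then $F_{ij}$ is of type $(r-\delta,\ 2a+Cd\log n,\ G)$.
\end{Lem}

\begin{proof}
Let $\Pi$ be the projection onto the first $k$ coordinates. Differentiating $T(t,\sigma)\Pi T(\sigma,s)$ along $[s,t]$ gives
\[
 \Pi T(t,s)-T(t,s)\Pi=\int T(t,\sigma)\bigl(\Pi B(1-\Pi)-(1-\Pi)B\Pi\bigr)T(\sigma,s)\,|d\sigma|.
\]
By \eqref{B}, the block $\Pi B(1-\Pi)$ has the single entry $\zeta h_k$, and $|(1-\Pi)B\Pi|\le2\mu+h_k$. Taking corners and inserting the definition of $F$, we find
\[
 F_{ij}(t,s)\le\int\Bigl(\frac{F_{ik}F_{k+1,j}}{w_k^2}
 +(2\mu+h_k)h_k\,\frac{F_{i,k+1}F_{kj}}{w_{k-1}w_{k+1}}\Bigr)|d\sigma| .
\]
In each product the first $F$ is evaluated at $(t,\sigma)$ and the second at $(\sigma,s)$; the other factors are evaluated at $\sigma$. By \eqref{hk} and Bernstein's inequality, $h_k\le(d+n\mu)/w_k$. Hence
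\[
 \log F_{ij}(t,s)\le2a+G|t-s|+C\log n+2\max_{[s,t]}\log\frac1{w_{k-1}w_kw_{k+1}}.
\]
Apply this at $(t+v,s+v)$ and average over the circle $v=\delta e^{\ii\theta}$. The distance from a given point to the line containing the translated segment has the form $|\beta-\delta\sin(\theta-\theta_0)|$ with $\beta$ real. So Lemma~\ref{poly}(3) bounds the average of the last term by $Cd\log(1/\delta)$.
\end{proof}

Iterating this lemma would double $a$ at every step. To prevent this we shall trade $a$ for a small increase of $G$, by comparing each point with its mirror image in a line. This requires a maximum principle on the totally real plane $\tau'=\bar\tau$.

\subsection{A maximum principle}
Let $\mathcal R=\{|\Re\tau|\le1,\ 0\le\Im\tau\le1\}$, and let $\partial$ be the Wirtinger derivative $\partial/\partial\tau$.

\begin{Lem}\label{maxp}
Let $0<\e\le1/20$ and $D\ge1$. Let $f(\tau,\tau')$ be an entire function annihilated by a nonzero operator $P=\sum_{j=0}^D\partial^j\circ q_j(\tau)$, where the $q_j$ are polynomials of degree at most $D$. Suppose that $|f|\le1$ whenever
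\begin{equation}\label{layer}
 \dist(\tau,\partial\mathcal R)\le4\e,\qquad|\tau'-\bar\tau|\le4\e.
\end{equation}
Then $|f(\tau,\bar\tau)|\le(D/\e)^{CD}$ for all $\tau\in\mathcal R$.
\end{Lem}

\begin{proof}
We use H\"ormander's argument for operators with constant coefficients \cite{Hor}; see also \cite{Tre}. Let $u$ be smooth with compact support in $|\tau|<2$, and work in $L^2(\C)$. For any polynomial $Q$ in $\tau$ and $\partial$, the formal adjoint $Q^*$ is a polynomial in $\bar\tau$ and $\bar\partial$. It therefore commutes with all polynomials in $\tau$ and $\partial$, and in particular $\|Q^*u\|=\|Qu\|$. With $Q'=Q\tau-\tau Q$ we obtain
\[
 \|Q'u\|^2=(\tau Q'^*u,Q^*u)-(\tau Qu,Q'u)\le4\|Qu\|\,\|Q'u\|.
\]
Thus $\|Q'u\|\le4\|Qu\|$.

Put $[Q]=\max_{i\le D}\|\partial^iQu\|$. From $\partial^iQ'=(\partial^iQ)'-i\partial^{i-1}Q$ we get $[Q']\le(D+4)[Q]$. Write $P^{(i)}$ for the result of applying the operation $Q\mapsto Q'$ to $P$ $i$ times. The binomial theorem gives
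\[
 q_j=\sum_{i=0}^{D-j}\frac{(-1)^i}{i!\,j!}\,\partial^iP^{(i+j)},
 \qquad\text{so}\qquad \|q_ju\|\le e(D+4)^D[P].
\]

Normalize $P$ by $\max_j\max_{|\tau|\le2}|q_j|=1$, and let $q$ be a coefficient attaining this maximum. Take a cutoff $\chi$ equal to $1$ on the $2\e$-neighbourhood of $\mathcal R$, supported in its $3\e$-neighbourhood, and with $|\partial^i\chi|\le(CD/\e)^i$ for $i\le2D$. For $|v|\le2\e$ put
\[
 u(\tau)=\chi(\tau)f(\tau,\bar\tau+v).
\]
The operator $\partial$ acts only on the first argument of $f$, so $Pu=0$ on the $2\e$-neighbourhood of $\mathcal R$. On the rest of the support we use \eqref{layer} and Cauchy's inequalities on disks of radius $\e$. This gives $[P]\le(D/\e)^{CD}$, and hence $\|qu\|\le(D/\e)^{CD}$.

Fix $\tau_0\in\mathcal R$. Integrating over $v$, we see that the mean of $|qf|^2$ over the bidisk of radius $\e$ about $(\tau_0,\bar\tau_0)$ is at most $(D/\e)^{CD}$. The mean of $\log|q|$ over this bidisk is at least $-D\log(C/\e)$, by Lemma~\ref{poly}(3). The mean of $\log|f|$ is at least $\log|f(\tau_0,\bar\tau_0)|$. Concavity of the logarithm finishes the proof.
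\end{proof}

\begin{Lem}\label{smooth}
If $F_{ij}$ is of type $(r,b,G)$ with $r\le1-\delta$ and $b,G\ge0$, then it is of type
$\bigl(r-2\delta,\ Cd\log(b+G+n),\ G+b/\delta\bigr)$.
\end{Lem}

\begin{proof}
Let $|t_0|,|s_0|\le r-2\delta$. If $|t_0-s_0|\ge\delta$, there is nothing to prove. Otherwise substitute
\[
 t=\tfrac12(t_0+s_0)+\delta\zeta\tau,\qquad s=\tfrac12(t_0+s_0)+\delta\zeta\tau'.
\]
Choose $|\zeta|=1$ so that $(t_0,s_0)$ corresponds to $(\ii\kappa,-\ii\kappa)$, where $\kappa=|t_0-s_0|/(2\delta)$. Pair the matrix in \eqref{hol} with two constant unit vectors realizing its norm at $(t_0,s_0)$, and call the resulting entire function $f_0(\tau,\tau')$. Put
\[
 f=e^{-\Phi(\tau)}f_0,\qquad \Phi=b\tau^2-2\ii(b+G\delta)\tau,\qquad
 \e=\frac1{20(b+G+\mu+nd)}.
\]

On the top and the two vertical sides of $\mathcal R$ we have $\Re\Phi\ge b+2G\delta\Im\tau$, and on the bottom side $\Re\Phi\ge0$. For $\tau'=\bar\tau$ we have $|t-s|=2\delta\Im\tau$. Use the hypothesis near the first three sides, and Lemma~\ref{apriori} near the bottom, where $|t-s|\le C\e\delta$. This shows that $|f|\le C$ on the set \eqref{layer}.

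Next, $f=\eta(\tau)\tilde x(\tau,\tau')$, where $\eta$ is a polynomial row of degree at most $d$ and $\partial\tilde x=(\delta\zeta A-\Phi')\tilde x$. The last matrix has degree less than $m$. Let $P=\sum_{j\le2n}\partial^j\circ q_j$ with $\deg q_j\le2d$. Then $Pf=\eta_P\tilde x$, where $\eta_P$ is a polynomial row of degree at most $3d+2nm\le4d$ that depends linearly on $P$. Since $(2n+1)(2d+1)>n(4d+1)$, some $P\ne0$ has $\eta_P=0$.

Lemma~\ref{maxp} with $D=2d$ now gives
\[
 \log F_{ij}(t_0,s_0)\le Cd\log(d/\e)+\Re\Phi(\ii\kappa).
\]
Finally, $d/\e\le(b+G+n)^C$ and $\Re\Phi(\ii\kappa)\le(G+b/\delta)|t_0-s_0|$.
\end{proof}

\subsection{Proof of Proposition~\ref{growth}}
Let $a=C_0d\log n$ with a large absolute constant $C_0$. We show by induction on $\nu=0,\dots,\nu_0$ that every $F_{ij}$ with $j-i\le2^\nu+1$ is of type
\[
 \bigl(1-(1+3\nu)\delta,\ a,\ \mu+1+3\nu a/\delta\bigr).
\]
For $\nu=0$ this is Lemma~\ref{apriori}. If $2^{\nu-1}+1<j-i\le2^\nu+1$, apply Lemma~\ref{compose} with $k=i+2^{\nu-1}$, and then Lemma~\ref{smooth} with $b=3a$. The additive term produced by the latter is at most $Cd(\log n+\log C_0)$, which is at most $a$ if $C_0$ is large. This completes the induction.

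Thus all $F_{ij}$ are of type $(\frac12,\ a,\ \mu+Cd\log^3n)$. The proposition follows from
\[
 |y(t)|\le\sum_j|T_{1j}(t,s)|\,|z_j(s)|\le\sum_jF_{1j}(t,s)\,\varphi_j(s)/w_j(s).\qed
\]

\subsection{Proof of Theorem~\ref{upper}}\label{sec:proof}
If $m>n$ or $M>n^3m$, the theorem follows from \eqref{cubic}. Otherwise, since $|A_k|\le M$, we have $\mu(s)\le4e^4M\le n^{12}$. For $|s|=1$ apply Proposition~\ref{growth} to the disk $|t-s|\le4/m$, rescaled to the unit disk. Since $\Psi_{4/m}\le4^n\Psi$, and all these disks lie in $|t|\le3$, Lemma~\ref{poly}(3) gives
\[
 \log\frac{|y(Rs)|}{\Psi(s)}\le\mu(s)+Cd\log^3n+d\log\Bigl(1+\frac6{\dist(s,E)}\Bigr).
\]
Here $E$ is a set of at most $nd$ points that does not depend on $s$. The mean of the last logarithm over $|s|=1$ is at most
\[
 2\log\Bigl(1+\sum_{a\in E}\av{(6/|s-a|)^{1/2}}_1\Bigr)\le C\log n.
\]
Now \eqref{count} and \eqref{mu} give $N\le C(md\log^3n+M)$. \qed

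\section{Systems with many zeros}\label{sec:ex}

We first make a small system imitate an arbitrary polynomial of degree about $d$. We then pass the polynomial through a chain of Cauchy transforms. Each transform adds one to the dimension and contributes about $d$ zeros.

All systems in this section are upper triangular. Multiplying the $j$th coordinate by $\lambda^{j-1}$ with $\lambda$ large leaves the first coordinate unchanged and makes the off-diagonal entries as small as we please. So, to ensure $|A|\le1$ in $\mathbb D$, it suffices to bound the diagonal entries by $\frac12$.

\subsection{Imitating a polynomial}

\begin{Lem}\label{source}
Let $Q$ be a polynomial of degree at most $D=\nu^2(m-1)-1$. For small $\eta>0$ there is an upper triangular system of dimension $2\nu$ and degree less than $m$, with constant diagonal entries in $[0,\nu\eta]$, that has the following property. It has a solution in exponential polynomials whose first component $Q_\eta$ tends to $Q$ locally uniformly as $\eta\to0$, and $Q_\eta(t)=O(e^{2|t|})$ uniformly in $\eta$.
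\end{Lem}

\begin{proof}
Let $Q_\eta$ solve $\prod_{j=1}^\nu(\frac d{dt}-j\eta)^{\nu(m-1)}Q_\eta=0$ and have the same $D$-jet at $0$ as $Q$. The companion matrix of this equation tends to a nilpotent Jordan block, which gives the convergence and the growth estimate.

The function $x_1=Q_\eta$ is a combination of the $e^{j\eta t}$ with polynomial coefficients of degree less than $\nu(m-1)$. Define $x_2,x_3,\dots$ by division with remainder:
\[
 x_i'=t^{m-1}x_{i+1}+\sum_jv_{ij}(t)e^{j\eta t},\qquad\deg v_{ij}<m-1.
\]
The degrees drop by at least $m-1$ at each step, so $x_{\nu+1}=0$. The vector $(x_1,\dots,x_\nu,e^{\eta t},\dots,e^{\nu\eta t})$ is the required solution.
\end{proof}

Take $Q=t^D$ with $\nu=\lfloor n/2\rfloor$, and consider also $y=e^{Mt}-1$, which comes from $A=\operatorname{diag}(M,0,\dots,0)$. These two examples give
\begin{equation}\label{base}
 Z(n,m,M)\ge c(d+M)\qquad(M\ge1).
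\end{equation}

\subsection{Contours and orthogonal polynomials}
Let $C_1$ be a large absolute constant, and put
\[
 \ell=\min\bigl\{\lfloor n/2\rfloor,\ \lfloor m/(C_1\log d)\rfloor\bigr\}.
\]
We have $\min\{n,m/\log d\}\ge c\min\{n,m/\log n\}$, as one sees by treating $m\le n^2$ and $m>n^2$ separately. By \eqref{base}, it therefore remains to construct an example with $c\ell d$ zeros, and we may assume that $\ell$ exceeds any given absolute constant.

Put $\nu=\lfloor n/4\rfloor$, $D=\nu^2(m-1)-1\asymp d$, $\kappa=\lfloor m/2\rfloor$ and $\e=d^{-8}$. For $k$ modulo $\ell$ let
\[
 a_k=(1+1/\ell)\,e^{2\pi\ii k/\ell},\qquad V_k(t)=d^{20}\bigl((t/a_k)^\kappa-1\bigr)^2 .
\]
Then $\deg V_k'<m$, and the choice of $C_1$ ensures that
\begin{equation}\label{Vsmall}
 |V_k'|\le4d^{20}\kappa\,2^{-\kappa/\ell}\le1/(4n)\qquad\text{in }\mathbb D.
\end{equation}

The contour $\Gamma_k$ consists of a segment $I_k$ and two tails issuing from its ends:
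\begin{align*}
 I_k\colon\quad& s=a_k(1+\ii\tau/\kappa),&&|\tau|\le\e,\\
 \text{tails}\colon\quad& s=a_k\bigl((1\pm\ii\e/\kappa)^\kappa\pm\ii\tau\bigr)^{1/\kappa},&&\tau\ge0.
\end{align*}
We use the principal root and orient $\Gamma_k$ so that $\tau$ increases along $I_k$. On $I_k$ we have $(s/a_k)^\kappa=1+\ii\tau+O(\tau^2)$. It follows that
\begin{equation}\label{V}
 \begin{aligned}
 V_k&=-d^{20}\tau^2+O(d^{-4})&&\text{on }I_k,\\
 \Re V_k&\le-\tfrac12(d^4+d^{20}\tau^2)&&\text{on the tails}.
 \end{aligned}
\end{equation}
On the tails also $|s|\le C(1+\tau)$ and $|ds|\le C\,d\tau$. The contour $\Gamma_k$ lies in the region $|s|\ge1+1/\ell$, $|\arg(s/a_k)|\le\pi/(2\kappa)$. So the contours are at distance at least $1/\ell$ from each other and from $\mathbb D$. Put $\Omega_k=\{t:\dist(t,\Gamma_k)\ge1/(2\ell)\}$. In the next lemma we drop the index $k$.

\begin{Lem}\label{orth}
Let $f$ be continuous on $\Gamma$, with $|f|\le e^{d^2}$ on $\Gamma$ and $|f-1|\le1/d$ on $I$. There is a unique monic polynomial $Q$ of degree $D$ such that $\int_\Gamma Qpfe^V\,ds=0$ whenever $\deg p<D$. Its roots lie within $4\e$ of $a$, and for some constant $\gamma\ne0$
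\begin{equation}\label{second}
 \int_\Gamma\frac{Qfe^V}{t-s}\,ds=\frac{\gamma\,(1+\theta(t))}{(t-a)^{D+1}},\qquad
 |\theta|\le\tfrac12\ \text{ on }\Omega.
\end{equation}
\end{Lem}

\begin{proof}
For a polynomial $p$ of degree at most $D$, let $p^\#$ be the polynomial equal to $\bar p$ on $I$. Put $\|p\|^2=\int_I|p|^2e^{-d^{20}\tau^2}|ds|$. On the part $|\tau|\le d^{-10}$ of $I$ the weight is at least $1/e$. Expanding in the Legendre polynomials of that part, we get
\[
 |p(s)|,\ |p^\#(s)|\le(d|s|)^{Cd}\,\|p\|\qquad\text{on }\Gamma.
\]
Suppose that $|\tilde f|\le e^{2d^2}|s|$ on $\Gamma$ and $|\tilde f-1|\le1$ on $I$. By \eqref{V}, the tails contribute at most $e^{Cd^2-d^4/2}\|p\|^2$ to the integral below. Hence, with $\varsigma=\ii a/|a|$,
\begin{equation}\label{coerc}
 \Bigl|\int_\Gamma pp^\#\tilde fe^V\,ds-\varsigma\|p\|^2\Bigr|
 \le\Bigl(\max_I|\tilde f-1|+Cd^{-4}\Bigr)\|p\|^2 .
\end{equation}

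Taking $\tilde f=f$ shows that the bilinear form $\int p_1p_2fe^V\,ds$ is nondegenerate on polynomials of degree less than $D$. So $Q$ exists and is unique.

Suppose that $Q=(s-b)p$ with $|b-a|\ge4\e$. Put $\tilde f=f\cdot(s-b)/(a-b)$. Then the integral in \eqref{coerc} vanishes by orthogonality, while $|\tilde f-1|\le\frac12+\frac2d$ on $I$. This is a contradiction.

Finally, orthogonality to $(Q^\#(t)-Q^\#(s))/(t-s)$ shows that the left side of \eqref{second} equals
\[
 \frac1{(t-a)\,Q^\#(t)}\int_\Gamma QQ^\#\tilde fe^V\,ds,\qquad
 \tilde f=f\cdot\Bigl(1+\frac{s-a}{t-s}\Bigr).
\]
For $t\in\Omega$ this integral is $\varsigma\|Q\|^2(1+O(1/d))$, by \eqref{coerc}. The roots of $Q^\#$ also lie within $4\e$ of $a$, so $Q^\#(t)$ is a constant multiple of $(t-a)^D(1+O(D\ell\e))$.
\end{proof}

\subsection{A chain of Cauchy transforms}
The functions in the next lemma are complex analogues of the functions of the second kind of a Nikishin system \cite{Nik}. The orthogonality relations in the proof are those of \cite{GRS}, and a fixed-point treatment of such relations appears in \cite{Apt}.

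\begin{Lem}\label{nik}
There is a polynomial $y_0$ of degree $D$ such that the functions
\[
 y_k(t)=\int_{\Gamma_k}\frac{y_{k-1}(s)\,e^{V_k(s)}}{t-s}\,ds,\qquad k=1,\dots,\ell,
\]
satisfy $|y_k(t)|\asymp|\gamma_k|\,|t-a_{k+1}|^D/|t-a_k|^{D+1}$ for $|t|\le1$, with constants $\gamma_k\ne0$.
\end{Lem}

\begin{proof}
Let $\mathcal K_k$ be the compact convex set of polynomials
\[
 (t-a_k)^D+\sum_{j=1}^Dc_j(t-a_k)^{D-j},\qquad|c_j|\le(4D\e)^j.
\]
It contains every monic polynomial of degree $D$ with roots within $4\e$ of $a_k$. Each of its elements equals $(t-a_k)^D(1+O(d^{-6}))$ for $|t-a_k|\ge1/(2\ell)$.

Given $(P_1,\dots,P_\ell)\in\prod\mathcal K_k$, put $P_{\ell+1}=(t-a_1)^D$ and $H_0=1$. For $k=1,\dots,\ell$ in turn, let $Q_k$ be the monic orthogonal polynomial of degree $D$ for the weight $H_{k-1}e^{V_k}/P_{k+1}$ on $\Gamma_k$, and let
\[
 H_k(t)=\int_{\Gamma_k}\frac{Q_kH_{k-1}e^{V_k}}{P_{k+1}(s)\,(t-s)}\,ds .
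\]
We check inductively that Lemma~\ref{orth} applies. Suppose that $H_{k-1}$ is $1$ or has the form \eqref{second}. Let $f$ be $H_{k-1}/P_{k+1}$ divided by its value at $a_k$. Then $|f|\le C(C\ell)^{2D+1}\le e^{d^2}$ on $\Gamma_k$. Apply Cauchy's inequality on the disk $|s-a_k|\le1/(2\ell)$ to the bounded correction factors in $H_{k-1}$ and $P_{k+1}$. This gives $|f'/f|\le CD\ell$ on $I_k$, so $|f-1|\le1/d$ there. Thus $Q_k\in\mathcal K_k$, and $H_k$ has the form \eqref{second}.

All the integrals converge uniformly and the linear systems defining the $Q_k$ are nondegenerate. So the map $(P_k)\mapsto(Q_k)$ is continuous, and by Brouwer's theorem it has a fixed point.

At this point put $y_0=P_1$. If $y_{k-1}=P_kH_{k-1}$, then orthogonality to $(P_{k+1}(s)-P_{k+1}(t))/(t-s)$ gives $y_k=P_{k+1}H_k$. The estimate now follows from \eqref{second}.
\end{proof}

\subsection{Proof of Theorem~\ref{lower}}
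Apply Lemma~\ref{source} to $Q=y_0$, obtaining a matrix $A^{(0)}$ and a solution $x^{(0)}$. Given $A^{(k-1)}$ and $x^{(k-1)}$, put $B=A^{(k-1)}+V_k'\cdot\mathrm{Id}$ and $v=e^{V_k}x^{(k-1)}$. Then $v'=Bv$, and $v$ decays rapidly along $\Gamma_k$. Integration by parts shows that $\hat v(t)=\int_{\Gamma_k}v(s)\,ds/(t-s)$ satisfies
\[
 \hat v'=B\hat v+\pi_k,\qquad \pi_k(t)=-\int_{\Gamma_k}\frac{B(t)-B(s)}{t-s}\,v(s)\,ds .
\]
Here $\pi_k$ is a polynomial vector of degree less than $m$. So $x^{(k)}=(\hat v,1)$ solves the upper triangular system with matrix
\[
 A^{(k)}=\begin{pmatrix}B&\pi_k\\0&0\end{pmatrix},
\]
and it is bounded on $\Omega_k$. Moreover, every solution $u$ of the preceding system gives a solution $(e^{V_k}u,0)$ of the new one.

The last system has dimension $2\nu+\ell\le n$; we pad it with zeros. For small $\eta$ its diagonal entries are at most $\frac12$ in $\mathbb D$, by \eqref{Vsmall}. The first components of its solutions include the $\ell$ functions
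\[
 e^{V_{k+1}+\dots+V_\ell}\,x_1^{(k)},\qquad k=1,\dots,\ell,
\]
continued analytically from $\mathbb D$. As $\eta\to0$, dominated convergence gives $x_1^{(k)}\to y_k$ uniformly on $\Omega_k$. Fix a small $\eta$. By Lemma~\ref{nik} and \eqref{Vsmall}, suitable constant multiples $Y_k$ of these functions satisfy
\[
 \log|Y_k|=Du_k+O(\log\ell)\quad\text{for }|t|\le1,\qquad
 u_k=\log\Bigl|\frac{t-a_{k+1}}{t-a_k}\Bigr|.
\]

Since $\sum u_k=0$, we have $\max_ku_k\ge0$. On the arc of the unit circle of length $2/\ell$ centred at $a_k/|a_k|$, we have $|t-a_k|\le2/\ell$ and $|t-a_{k+1}|\ge5/\ell$. Therefore
\[
 \av{\max\nolimits_ku_k}_1\ge\tfrac1\pi\log\tfrac52>\tfrac14 .
\]
On the circle of radius $r=1-70/\ell$, on the other hand, $u_k\le|a_{k+1}-a_k|/|t-a_k|\le\frac1{10}$.

The average of $\log|\sum\zeta_kY_k|$ over independent uniformly distributed unimodular $\zeta_k$ is at least $\max_k\log|Y_k|$. So some combination $y=\sum\zeta_kY_k$ satisfies
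\[
 \av{\log|y|}_1-\av{\log|y|}_r\ge D/4-D/10-C\log\ell\ge D/10.
\]
By Jensen's formula, $y$ has at least $D/(10\log(1/r))\ge c\ell d$ zeros in $\mathbb D$. \qed

\section{Discussion and concluding remarks}

\subsection{Bounds on the individual coefficients}\label{sec:coef}
Suppose that $|A_k|\le M$ for all $k$. The triangle inequality, and Parseval's identity for the Hilbert--Schmidt norm, give $\av{|A|}_1\le M\sqrt{m\min\{m,n\}}$. So Theorem~\ref{upper} applies with this value. The triangular examples of \S\ref{sec:ex} have $|A_k|\le1$. It remains to show that the summand $M\sqrt{m\min\{m,n\}}$ is attained. For bounded $m$ this is shown by $e^{Mt}-1$.

For large $m$, fix a small absolute $\e>0$ and put $l=\lfloor\e m\rfloor$, $\nu=\min\{n-1,l\}$ and $L=\lfloor l/\nu\rfloor$. By Khinchin's inequality there is a polynomial $S$ of degree $L-1$ with coefficients $\pm1$ and $\av{|S|}_1\ge c\sqrt L$. Put $P_0=0$ and
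\[
 P_j=\frac Mm\,e^{\ii\alpha}\,t^{m-l}S(t^\nu)\sum_{k<\nu}(e^{2\pi\ii j/\nu}t)^k,\qquad j=1,\dots,\nu.
\]
The matrix $A=\operatorname{diag}(P_j')$ has $|A_k|\le M$. At each point of the unit circle one of the geometric sums has modulus at least $c\nu$. So for a suitable real $\alpha$, and by Parseval's identity,
\[
 m\av{\max\nolimits_j\Re P_j}_1\ge cM\nu\sqrt L,\qquad
 \av{\max\nolimits_j|tP_j'-mP_j|}_1\le\e M\nu\sqrt L,
\]
where $c$ does not depend on $\e$.

Let $(c_j)$ be a uniformly distributed unit vector. By Jensen's formula, the mean number of zeros of $\sum c_je^{P_j}$ in $\mathbb D$ is $\langle\sum p_j\Re(tP_j')\rangle_1$, where the weights $p_j$ are proportional to $e^{2\Re P_j}$ and sum to one. Since $\sum p_j\Re P_j\ge\max_j\Re P_j-\log n$, this mean is at least
\[
 (c-\e)M\nu\sqrt L-m\log n .
\]
Here $\nu\sqrt L\asymp\sqrt{m\min\{m,n\}}$, and the term $m\log n$ is absorbed by the lower bound $cd$ already proved.

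\subsection{Fixed degree}
If $m$ is fixed and $1\le M\le n$, the logarithms disappear: $Z(n,m,M)$ has the exact order $n^2$, with constants depending on $m$.

Indeed, for large $n$ apply Proposition~\ref{growth} to the disk of radius $R_0=n^{1/m}$, where the rescaled matrix is bounded by $mn^2$. Take $|s|=1$ and $|t|=\sqrt{R_0}$. The rescaled distance between these points is at most $2n^{-1/(2m)}$, so the middle term of the proposition is at most $d\log n$. The mean of the last term is at most $Cd\log n$, as in \S\ref{sec:proof}. Since $\Psi_{R_0}\le(mR_0)^n\Psi$, Lemma~\ref{reverse} and Jensen's formula give $N\log(\sqrt{R_0}/2)\le Cd\log n$. Hence $N\le Cn^2m^2$. The lower bound is \eqref{base}.

\subsection{What remains open}
When $m<n\log n$ and $M<n^2m^2\log^3n$, our two theorems in general determine $Z(n,m,M)$ only up to the factor $\log^4n$. Three of these logarithms come from the dyadic induction of \S\ref{sec:low}. The fourth comes from the distance $(\log d)/m$ at which the contours of \S\ref{sec:ex} must be kept from the disk. We have not determined the correct power of $\log n$ in this range.

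\end{document}
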